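\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Concentration of simple random tensors\\ under minimal moment assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the expected operator-norm deviation of a sum of i.i.d.\ simple random tensors of order $p\ge2$ for an arbitrary distribution on a Hilbert space. The bound contains no dimensional or logarithmic factor. It matches a lower bound up to an arbitrarily small, but necessary, increase of one moment exponent. We also show that the sub-Gaussian rate of Al-Ghattas, Chen and Sanz-Alonso holds under $2p$ moments, up to the largest summand, and under $2p-2+\eps$ moments when the norm is bounded. Both thresholds are optimal. The proof rests on a contraction principle for Lipschitz functions that vanish on most of the sample.
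\end{abstract}

\section{Introduction}

This paper determines how many moments a random vector needs for its sample moment tensors to concentrate at the Gaussian rate. Let $X,X_1,\dots,X_N$ be i.i.d.\ random variables in a separable Hilbert space $H$, and let $p\ge2$ be an integer. Our first main result, Theorem~\ref{thm:general}, gives for every $\eps>0$
\[
\E\bigg\|\frac1N\sum_{i=1}^N X_i^{\otimes p}-\E X^{\otimes p}\bigg\|
\lesssim_{p,\eps}\frac1{\sqrt N}\sup_{\|v\|\le1}\Big\|\,|\ip Xv|^{p-1}\|X\|\,\Big\|_{L_{2+\eps}}+\frac1N\,\E\max_{i\le N}\|X_i\|^p .
\]
With $\eps=0$ the inequality is false, and it reverses after a truncation and up to a centering term. For centered $X$ with covariance $\Sigma$, Theorem~\ref{thm:moments} replaces the first term on the right by
\[
\|\Sigma\|^{p/2}\sqrt{\frac{r(\Sigma)}N},\qquad r(\Sigma):=\frac{\Tr(\Sigma)}{\|\Sigma\|},
\]
as soon as the $L_{2p}$ and $L_2$ norms of the marginals are equivalent. If $\|X\|^2\lesssim\Tr(\Sigma)$, then $2p-2+\eps$ moments suffice. Al-Ghattas, Chen and Sanz-Alonso \cite{ACS} obtained this rate for sub-Gaussian data. To our knowledge, both moment thresholds are new already for the sample covariance. The upper bounds come from Theorem~\ref{thm:process}, an estimate for $L_p$ empirical processes indexed by linear functionals.

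\subsection{Outline}
The results are stated and compared with earlier work in Section~\ref{sec:main}. Section~\ref{sec:tensors} derives the tensor bounds from Theorem~\ref{thm:process} and proves their optimality. Theorem~\ref{thm:process} is proved in Section~\ref{sec:process}, with two lemmas left to the appendix. Section~\ref{sec:conclusions} lists open questions.

\subsection{Notation}
We write $A\lesssim_\tau B$ if $A\le CB$ with $C$ depending only on $\tau$, and $A\asymp_\tau B$ if the reverse bound also holds. The closed unit ball of $H$ is $B_H$, and suprema in $v$ run over $B_H$ unless stated otherwise. For $z\in\R$ and $c>0$, $[z]_c$ is the point of $[-c,c]$ nearest to $z$. The sequences $(\eps_i)$ and $(g_i)$ consist of independent symmetric signs and independent standard Gaussians, independent of the data.

\section{Main results}\label{sec:main}
Subsection~\ref{sub:tensors} treats tensors, and Subsection~\ref{sub:process} the empirical process behind them.

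\subsection{Concentration of simple random tensors}\label{sub:tensors}

Assume throughout that $\E\|X\|^p<\infty$. We view $X^{\otimes p}$ as the multilinear form $(v_1,\dots,v_p)\mapsto\prod_k\ip X{v_k}$, with the operator norm. The norm of a symmetric form on a Hilbert space can be computed on the diagonal, so the quantity of interest is
\[
\Delta_N:=\bigg\|\frac1N\sum_{i=1}^N X_i^{\otimes p}-\E X^{\otimes p}\bigg\|=\sup_v\bigg|\frac1N\sum_{i=1}^N\ip{X_i}v^p-\E\ip Xv^p\bigg|.
\]
Define
\[
m_N:=\E\max_{i\le N}\|X_i\|^p,\qquad \bar X:=X\,\one\{\|X\|^p\le2m_N\},\qquad
\sigma_a(X):=\sup_v\Big\|\,|\ip Xv|^{p-1}\|X\|\,\Big\|_{L_a}.
\]
For $p=2$, $\sigma_2(X)^2=\|\E(X\otimes X)^2\|$ is the usual matrix variance parameter.

\begin{theorem}\label{thm:general}
For every distribution of $X$, every integer $p\ge2$ and every $a>2$,
\[
\frac{\sigma_2(\bar X)}{\sqrt N}+\frac{m_N}N\ \lesssim\ \E\Delta_N+\frac{\|\E X^{\otimes p}\|}{\sqrt N}\ \lesssim_{p,a}\ \frac{\sigma_a(\bar X)}{\sqrt N}+\frac{m_N}N .
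\]
The upper bound is false for $a=2$.
\end{theorem}

The centering term in the middle is needed for the lower bound, since $\Delta_N=0$ when $X=\pm1$ and $p$ is even.

In the next two theorems $X$ is centered, with covariance $\Sigma\ne0$ of finite trace. For $q\ge2$, let $\kappa_q$ be the least constant such that
\[
\|\ip Xv\|_{L_q}\le\kappa_q\|\ip Xv\|_{L_2},\qquad v\in H.
\]

\begin{theorem}\label{thm:moments}
Let $p\ge2$ be an integer.
\begin{enumerate}[(i)]
\item If $p<q\le2p$, then
\[
\E\Delta_N\lesssim_{p,q}\kappa_q^p\,\|\Sigma\|^{p/2}\Big(\frac{r(\Sigma)}N\Big)^{1-p/q}+\frac{m_N}N .
\]
\item If $q>2p-2$ and $\frac{p-1}q+\frac1b=\frac12$, then
\[
\E\Delta_N\lesssim_{p,q}\kappa_q^{p-1}\|\Sigma\|^{(p-1)/2}\,\frac{(\E\|X\|^b)^{1/b}}{\sqrt N}+\frac{m_N}N .
\]
In particular, if $\|X\|^2\le K^2\Tr(\Sigma)$ almost surely, then
\[
\E\Delta_N\lesssim_{p,q}\|\Sigma\|^{p/2}\bigg(K\kappa_q^{p-1}\sqrt{\frac{r(\Sigma)}N}+K^p\,\frac{r(\Sigma)^{p/2}}N\bigg).
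\]
\item Suppose that $\kappa_{2p}\le\kappa$ and that, for a unit leading eigenvector $v_1$ of $\Sigma$, the variable $\ip X{v_1}/\|\Sigma\|^{1/2}$ has a density bounded by $D$. Then
\[
\E\Delta_N\asymp_{p,\kappa,D}\|\Sigma\|^{p/2}\sqrt{\frac{r(\Sigma)}N}+\frac{m_N}N .
\]
\end{enumerate}
\end{theorem}

Light tails give exponential probability bounds. We call $X$ \emph{log-concave} if its finite-dimensional projections are log-concave, and \emph{sub-Gaussian} if $\|\ip Xv\|_{\psi_2}\lesssim\|\ip Xv\|_{L_2}$ for all $v$.

\begin{theorem}\label{thm:tail}
Let $p\ge2$ be an integer. Suppose that $X$ is log-concave, and set $\alpha=1$; or that $X$ is sub-Gaussian and $p>2$, and set $\alpha=2$. For $u\ge1$, with probability at least $1-e^{-u}$,
\[
\Delta_N\lesssim_p\|\Sigma\|^{p/2}\bigg(\sqrt{\frac{r(\Sigma)}N}+\frac{r(\Sigma)^{p/2}}N+\sqrt{\frac uN}+\frac{u^{p/\alpha}}N\bigg).
\]
Moreover, every log-concave $X$ satisfies
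\[
\E\Delta_N\asymp_p\|\Sigma\|^{p/2}\bigg(\sqrt{\frac{r(\Sigma)}N}+\frac{r(\Sigma)^{p/2}}N\bigg).
\]
\end{theorem}

Proposition~\ref{prop:examples} shows that the conditions $a>2$, $q>p$ and $q>2p-2$ cannot be relaxed, and that the power of $N$ in Theorem~\ref{thm:moments}(i) cannot be improved. The next two remarks compare these results with the literature.

\begin{remark}\label{rem:higher}
The closest earlier result is \cite[Theorem 2.1]{ACS}. It gives the tail bound of Theorem~\ref{thm:tail} with $\alpha=2$ for sub-Gaussian data, and the two-sided expectation bound for Gaussian data. Theorems~\ref{thm:moments} and~\ref{thm:tail} contain that result, except for the tail bound at $p=2$, which goes back to Koltchinskii and Lounici \cite{KL}. Abdalla and Vershynin \cite{AV} found a shorter proof in the sub-Gaussian case. Chen and Sanz-Alonso \cite{CS} treated asymmetric tensors, and also log-concave vectors that are isotropic and unconditional. For general log-concave vectors, the sample size $N\asymp d^{p/2}$ in $\R^d$ is due to \cite{ALPT}, and Zhivotovskiy \cite{Zhi} obtained the rate $\sqrt{r(\Sigma)/N}$ for $N\gtrsim r(\Sigma)^{p-1}$ with probability $1-CNe^{-\sqrt{r(\Sigma)}}$.

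For heavy tails, let $X\in\R^d$ satisfy $\|X\|\lesssim\sqrt d$ and $\sup_v\|\ip Xv\|_{L_q}\lesssim1$. To approximate all $p$-th moments of the marginals, $O(d^{p/2}\log d)$ samples suffice when $q=p$, by Gu\'edon and Rudelson \cite{GR}. Vershynin \cite{Ver} removed the logarithm for $p>2$ and $q=4p$, and pointed out the gap between these assumptions. Theorem~\ref{thm:process} and \eqref{eq:young} below close the gap for i.i.d.\ samples: $O(d^{p/2})$ samples suffice for all real $q>p\ge2$.

Oliveira, Rico and Thompson \cite{ORT} recently constructed a robust estimator of $\E X^{\otimes p}$ with rate $(r(\Sigma)/N)^{1-p/q}$ for $p\le q\le2p$. For $q>p$, Theorem~\ref{thm:moments}(i) shows that the plain sample mean has this rate in expectation, apart from its largest summand.
\end{remark}

\begin{remark}\label{rem:cov}
Let $p=2$. The matrix Rosenthal inequality of \cite{JMSW} has the two terms of Theorem~\ref{thm:general} with $a=2$, each multiplied by a power of the logarithm of an effective rank; see also \cite{Rud}. For rank-one summands, Theorem~\ref{thm:general} trades both logarithms for $\eps$ more moments.

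For isotropic $X\in\R^d$ and $N\ge2d$, Tikhomirov \cite{Tik} bounded $\Delta_N$, with probability $1-1/d$, by $\max_i\|X_i\|^2/N$ plus $\sqrt{d/N}$ if $q>4$, and plus $(d/N)^{1-2/q}\log^4(N/d)$ if $2<q\le4$. Dimension-free versions for $q>4$ appear in \cite{AZ,JMSW}. Theorem~\ref{thm:moments}(i) gives a dimension-free expectation bound without the logarithm for $2<q\le4$, and so reaches the Bai--Yin rate at the endpoint $q=4$. Part (ii) improves the power as well: for vectors of bounded norm, the rate is $\sqrt{r(\Sigma)/N}+r(\Sigma)/N$ for every $q>2$.
\end{remark}

\subsection{$L_p$ empirical processes}\label{sub:process}
Now let $p\ge2$ be real. Given $a,b\in(2,\infty)$ with $1/a+1/b=1/2$ and $\theta\in[0,1]$, put
\[
\sigma_{a,\theta}(X):=\sup_v\Big\|\,|\ip Xv|^{p-1}\|X\|^{1-\theta}\Big\|_{L_a}\cdot\Big\|\,\|X\|^\theta\Big\|_{L_b}.
\]
Each $\sigma_{a,\theta}$ is an upper bound for $\sigma_2$ by H\"older's inequality, and $\sigma_{a,0}=\sigma_a$. The next theorem says that each of them controls the whole supremum.

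\begin{theorem}\label{thm:process}
Let $\ell:\R\to\R$ be locally Lipschitz with $|\ell'(x)|\le|x|^{p-1}$ almost everywhere. Then
\[
\E\sup_v\bigg|\frac1N\sum_{i=1}^N\ell(\ip{X_i}v)-\E\ell(\ip Xv)\bigg|\lesssim_{p,a}\frac{\sigma_{a,\theta}(\bar X)}{\sqrt N}+\frac{m_N}N .
\]
\end{theorem}

\begin{remark}
The theorem applies to $\ell(x)=|x|^p/p$ and to its truncations. It concerns linear functionals on a Hilbert ball, so it does not contain \cite[Theorem 2.2]{ACS}, which allows any sub-Gaussian class.
\end{remark}

\section{Concentration of simple random tensors}\label{sec:tensors}

We first deduce the three tensor theorems, and then prove the lower bounds that they use. Set $M:=(2m_N)^{1/p}$. By Markov's inequality, $\max_i\|X_i\|\le M$ with probability at least $1/2$. Summing over the disjoint events that $i$ is the only index with $\|X_i\|>M$ gives
\begin{equation}\label{eq:trunc}
N\,\E\|X\|^p\one\{\|X\|>M\}\le2m_N .
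\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Apply Theorem~\ref{thm:process} with $\ell(x)=x^p/p$ and $\theta=0$. Since \eqref{eq:trunc} gives $\|\E X^{\otimes p}\|\le\sigma_2(\bar X)+2m_N/N$, the upper bound follows. The other assertions are Propositions~\ref{prop:lower}(a) and~\ref{prop:examples}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Part (ii) is Theorem~\ref{thm:process} with $\theta=1$ and $a=q/(p-1)$.

For (i), let $L\ge\sup_v\|\ip Xv\|_{L_q}$ and $R\ge(\E\|X\|^q)^{1/q}$. Choose $1/b=1/p-1/q$. The condition $q\le2p$ gives $b\ge q$ and $q/a=1+q(p-2)/(2p)\le p-1$. As $\|\bar X\|\le M$,
\[
\sigma_{a,1}(\bar X)\le M^{p-1-q/a}L^{q/a}\cdot M^{1-q/b}R^{q/b}=M^{p-q/2}L^{q/2}(R/L)^{q/b}.
\]
The weighted arithmetic--geometric mean inequality, with weights $1-q/(2p)$ and $q/(2p)$, yields
\begin{equation}\label{eq:young}
\sqrt N\,\sigma_{a,1}(\bar X)\le M^p+L^pN^{p/q}(R/L)^{2-2p/q}.
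\end{equation}
We may take $L=\kappa_q\|\Sigma\|^{1/2}$ and, by Minkowski's inequality in $L_{q/2}$, $R=\kappa_q\Tr(\Sigma)^{1/2}$. Theorem~\ref{thm:process} now gives (i). Part (iii) follows from (i) with $q=2p$ and Proposition~\ref{prop:lower}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Assume $\|\Sigma\|=1$ and write $r=r(\Sigma)$. For $t\ge1$ and $v\in B_H$,
\[
\P(|\ip Xv|>Ct)\le e^{-t^\alpha},\qquad \P\big(\|X\|>C(\sqrt r+t)\big)\le e^{-t^\alpha}.
\]
For log-concave vectors these are Borell's lemma and Paouris' inequality in the form of \cite{ALLOPT}; for sub-Gaussian vectors see \cite{HKZ}. They pass to $H$ by finite-dimensional approximation. Hence $m_N\lesssim_p r^{p/2}+\sqrt N$, and $\max_i\|X_i\|^p\lesssim_p r^{p/2}+\sqrt N+u^{p/\alpha}$ with probability at least $1-e^{-u}$. Also $m_N\ge r^{p/2}$, and a log-concave density on $\R$ of variance one is bounded by one \cite{LV}. The expectation bound therefore follows from Theorem~\ref{thm:moments}(iii).

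For the tail bound, let $\tau=A(1+N/u)^{1/(2p)}$, with $A=A(p)$ large, and let $\ell(x)=([x]_\tau)^p$. Let $Z$ be the supremum of $|\sum_i(\ell(\ip{X_i}v)-\E\ell(\ip Xv))|$. The summands are bounded by $2\tau^p$ and have variance $\lesssim_p1$. Talagrand's inequality \cite[Theorem 12.5]{BLM} gives $Z\lesssim_p\E Z+\sqrt{Nu}+u\tau^p$ with probability at least $1-e^{-u}$. Here $u\tau^p\lesssim_p u+\sqrt{Nu}$, and $\E Z\lesssim_p\sqrt{Nr}+m_N$ by Theorem~\ref{thm:process} with $\theta=1$ and $b=2p$.

It remains to bound the excess $|x^p-\ell(x)|=(|x|^p-\tau^p)_+$. Its mean at $x=\ip Xv$ is at most $\E\ip Xv^{2p}/\tau^p\lesssim_p\sqrt{u/N}$. For its empirical sum, use Lemma~\ref{lem:order} with $Y=X$, $h=16$ and $n=N$. If $C_1$ is large enough, the event
\[
D_j>C_1\big(\log(eN/j)+u/j\big)^{1/\alpha}
\]
has probability at most $e^{-j-u}$. Suppose that none of these events occurs. For $A$ large, $D_j\le\tau/2$ whenever $j\ge u$. Hence, for every $v$,
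\[
\sum_i\big(|\ip{X_i}v|^p-\tau^p\big)_+\le\sum_j(2\zeta_j)^p+\sum_{j<u,\ j\le N}(2D_j)^p
\lesssim_p\max_i\|X_i\|^p+\sum_{j<u}\Big(\sqrt{N/j}+(u/j)^{p/\alpha}\Big).
\]
The last sum is $\lesssim_p\sqrt{Nu}+u^{p/\alpha}$ because $p>\alpha$. The total failure probability is at most $3e^{-u}$, and we finish by replacing $u$ with $u+\log3$.
\end{proof}

\begin{proposition}\label{prop:lower}
(a) The lower bound in Theorem~\ref{thm:general} holds. (b) The lower bound in Theorem~\ref{thm:moments}(iii) holds.
\end{proposition}

\begin{proof}
Let $\mathcal R=\E\|\sum_i\eps_iX_i^{\otimes p}\|$. Desymmetrization and Jensen's inequality give
\begin{equation}\label{eq:desym}
m_N\le\mathcal R\le2N\,\E\Delta_N+\sqrt N\,\|\E X^{\otimes p}\|.
\end{equation}
Fix $v\in B_H$ and put $Y_i=\ip{X_i}v^{p-1}X_i$. Evaluating $p-1$ arguments of the tensor at $v$ and using the Khintchine--Kahane inequality, we get
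\begin{equation}\label{eq:kk}
\mathcal R\ge\E\Big\|\sum_i\eps_iY_i\Big\|\gtrsim\E\Big(\sum_i\|Y_i\|^2\Big)^{1/2}.
\end{equation}

(a) Let $S=\sum_i\|Y_i\|^2\one\{\|X_i\|\le M\}$. Then $\E S^2\le(\E S)^2+4m_N^2\,\E S$. If $\E S\ge4m_N^2$, H\"older's inequality gives $\E\sqrt S\ge(\E S)^{3/2}(\E S^2)^{-1/2}\ge\sqrt{\E S/2}$. Otherwise $\sqrt{\E S}\le2\mathcal R$. In both cases $\sqrt{\E S}\lesssim\mathcal R$. Take the supremum over $v$ and use \eqref{eq:desym}.

(b) Assume $\|\Sigma\|=1$, take $v=v_1$ and put $\xi_i=\ip{X_i}{v_1}$. Constants may depend on $p,\kappa,D$. The Paley--Zygmund inequality gives $\P(\|X\|^2\ge r(\Sigma)/2)\ge1/(4\kappa^4)$, while $\P(|\xi_1|\le1/(16D\kappa^4))\le1/(8\kappa^4)$. So $\E\|Y_1\|\gtrsim\sqrt{r(\Sigma)}$. By \eqref{eq:kk} and Jensen's inequality, $\mathcal R\gtrsim\sqrt N\,\E\|Y_1\|\gtrsim\sqrt{Nr(\Sigma)}$. With independent copies $\xi_i'$,
\[
N\,\E\Delta_N\ge\frac12\,\E\Big|\sum_i\eps_i(\xi_i^p-\xi_i'^{\,p})\Big|\gtrsim\sqrt N\,\E\big||\xi_1|-|\xi_1'|\big|^p\gtrsim\sqrt N,
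\]
where the last step uses the density bound. Since $\|\E X^{\otimes p}\|\le\kappa^p$, the right side of \eqref{eq:desym} is $\lesssim N\,\E\Delta_N$.
\end{proof}

The first two examples below are variants of the coupon collector construction.

\begin{proposition}\label{prop:examples}
Let $p\ge2$ be an integer.
\begin{enumerate}[(a)]
\item For $d\ge2$ there is an isotropic $X\in\R^d$ with $\|X\|=\sqrt d$, $\kappa_{2p-2}\lesssim_p1$ and $\sigma_2(X)\lesssim_p\sqrt d$, for which $\liminf_{N\to\infty}\sqrt N\,\E\Delta_N\gtrsim\sqrt{d\log d}$.
\item There are isotropic $X\in\R^d$ with $\|X\|=\sqrt d$ and $\kappa_p\lesssim_p1$ such that, for every $A\ge1$ and $N=\lceil Ad^{p/2}\rceil$, we have $\E\Delta_N\to\infty$ as $d\to\infty$.
\item If $p<q<2p$ and $\gamma>1-p/q$, no bound $\E\Delta_N\le C(N^{-\gamma}+m_N/N)$ holds for all $N$ and all symmetric real $X$ with $1\le\E X^2\le2$ and $\E|X|^q\le2$.
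\end{enumerate}
\end{proposition}

\begin{proof}
For $q\ge2$, let $X$ take each of the $2d$ values $\pm\sqrt d\,e_j$ with probability $d^{-q/2}/4$, and otherwise be uniform on $\{-1,1\}^d$. Then $X$ is isotropic, $\|X\|=\sqrt d$, and $\kappa_q\lesssim_q1$ by Khintchine's inequality.

(a) Take $q=2p-2$, so that $\sigma_2(X)\le\sqrt d\,\kappa_q^{p-1}$. For $j\ne k$, the variance of $\ip X{e_j}^p-\ip X{e_k}^p$ is at least $d^{p-q/2}=d$. Restrict the supremum in $\Delta_N$ to $e_1,\dots,e_d$, and apply the central limit theorem and Sudakov's minoration.

(b) Take $q=p$. The numbers of samples equal to any fixed finite collection of the points $\pm\sqrt d\,e_j$ converge jointly to independent Poisson variables of mean $A/4$. So for every $k$, with probability tending to one, some $j$ has at least $k$ samples at $\sqrt d\,e_j$ and none at $-\sqrt d\,e_j$. Testing at $e_j$ gives $\Delta_N\ge k/(2A)-3$.

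(c) Let $|X|=\tau$ with probability $\tau^{-q}$ and $|X|=1$ otherwise, and let $N=\lceil A\tau^q\rceil$ with $A\ge1$. Then $\tau^p/2\le m_N\le\tau^p$, so $\bar X=X$ and $\sigma_2(\bar X)\ge\tau^{p-q/2}$. For large $\tau$, Proposition~\ref{prop:lower}(a) gives $\E\Delta_N\ge c\sqrt A\,\tau^p/N$ with $c>0$ absolute. If $c\sqrt A\ge2C$, the proposed bound forces $\tau^p\le N^{1-\gamma}$, which fails as $\tau\to\infty$.
\end{proof}

\section{$L_p$ empirical processes}\label{sec:process}

Following Bourgain \cite{Bou} and \cite{ALPT}, we separate the large coefficients $\ip{X_i}v$ from the moderate ones. Here the cut-off depends on $\|X_i\|$. The large coefficients turn out to cost only as much as the largest summand. The moderate ones are divided into dyadic levels, and each level is estimated by a contraction principle, Theorem~\ref{thm:sparse}, that takes into account how few indices reach it.

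\subsection{Background and auxiliary results}

Let $Q$ be a finite set and $f:Q\to\R$. If $\phi_i$ is $\lambda_i$-Lipschitz and $z_i:Q\to\R$, then
\begin{equation}\label{eq:contraction}
\E\max_{v\in Q}\Big\{f(v)+\sum_ig_i\phi_i(z_i(v))\Big\}\le\E\max_{v\in Q}\Big\{f(v)+\sum_ig_i\lambda_iz_i(v)\Big\},
\end{equation}
and the same holds with $\eps_i$ in place of $g_i$. This is the contraction principle \cite[Theorem 4.12]{LT} with an additive term. It is proved one coordinate at a time: averaging over the sign of $g_i$ produces a maximum over pairs $v,v'$, in which $\phi_i(z_i(v))-\phi_i(z_i(v'))$ may be replaced by $\lambda_i(z_i(v)-z_i(v'))$.

For a standard Gaussian vector $g$ and a Lipschitz function $F$, Maurey's property $(\tau)$ \cite{Mau} and Jensen's inequality give $\E\exp(\inf_y\{F(y)+|g-y|^2/4\})\le\exp(\E F(g))$. Take $F(y)=\beta\max_v\{f(v)+\ip y{\psi(v)}\}$, where $\beta>0$ and the $\psi(v)$ are vectors. This yields
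\begin{equation}\label{eq:maurey}
\frac1\beta\log\E\exp\Big(\beta\max_{v\in Q}\big\{f(v)+\ip g{\psi(v)}-\beta|\psi(v)|^2\big\}\Big)\le\E\max_{v\in Q}\big\{f(v)+\ip g{\psi(v)}\big\}.
\end{equation}

The next two lemmas control the large coefficients; they are proved in Appendix~\ref{app}. The idea of moving $v$ into the span of a small part of the sample appears in \cite{Ver,Tik}, and in sample compression \cite{LW}. We carry it out with the orthogonal greedy algorithm \cite{DT}, which handles all order statistics at once.

\begin{lemma}\label{lem:order}
Let $Y,Y_1,\dots,Y_N$ be i.i.d.\ in $H$, let $h\ge2$ be an integer and let $n\ge N\P(Y\ne0)$. Put $F(\tau)=\sup_v\P(|\ip Yv|>\tau)$, and let $y_j^*(v)$ be the $j$-th largest of the numbers $|\ip{Y_i}v|$. There are random variables $D_1,\dots,D_N\ge0$, with $D_j=0$ for $j<h$, such that:
\begin{enumerate}[(a)]
\item for each $v\in B_H$ there are $\zeta_j\ge0$ with $y_j^*(v)\le\zeta_j+D_j$ and $\sum_j\zeta_j^2\le h\max_i\|Y_i\|^2$;
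\item for $\tau>0$ and an absolute constant $C$,
\[
\P(D_j>\tau)\le\Big(C\max\{1,n/j\}^{8/h}\,\frac{NF(\tau/2)}j\Big)^{j/8}.
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:peaks}
Let $2<s_1<s$, $n,\omega>0$ and $T\ge1$. Let $Y,Y_1,\dots,Y_N$ be i.i.d.\ in $B_H$, with $N\P(Y\ne0)\le n$ and $N\sup_v\E|\ip Yv|^s\le n\omega^s$. Then
\[
\E\sup_v\sum_{i=1}^N\ip{Y_i}v^2\,\one\{|\ip{Y_i}v|>T\omega\}\lesssim_{s,s_1}1+n\omega^2T^{2-s_1}.
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:process}}

The main tool is the following deterministic inequality, proved in Subsection~\ref{sub:sparse}.

\begin{theorem}\label{thm:sparse}
Let $u_1,\dots,u_N\in B_H$ and $\lambda_i,\omega_i>0$. Let $\phi_i:\R\to\R$ be $\lambda_i$-Lipschitz, vanish on $[-\omega_i,\omega_i]$, and satisfy $|\phi_i|\le\lambda_i\omega_i$. Put
\[
V=\sum_i\lambda_i^2,\qquad n=\sup_v\sum_i\lambda_i^2\,\one\{|\ip{u_i}v|>\omega_i/2\}.
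\]
Then, with the right side read as zero when $n=0$,
\[
\E\sup_v\Big|\sum_i\eps_i\phi_i(\ip{u_i}v)\Big|\lesssim\sqrt{n\log(eV/n)}.
\]
\end{theorem}

\begin{remark}
The ordinary contraction principle gives $\sqrt V$. When the widths $\omega_i$ are all equal, estimates of this type are familiar from margin bounds in learning theory \cite{SST,LS}. We need arbitrary widths, with no loss in the number of scales. The way the scales share one Euclidean budget in the proof is related to Talagrand's ellipsoid theorem \cite{Tal} and to its uses in \cite{GR,vH}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:process}]
Constants may depend on $p$ and $a$. We may assume $\ell(0)=0$, so that $|\ell(x)|\le|x|^p$. By \eqref{eq:trunc} and symmetrization, it suffices to prove that
\begin{equation}\label{eq:goal}
\E\sup_v\Big|\sum_i\eps_i\ell(\ip{X_i}v)\Big|\lesssim\sqrt N\,\sigma_{a,\theta}(X)+M^p\qquad\text{whenever }\|X\|\le M .
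\end{equation}
Replacing $X,M,\ell$ by $cX,\,cM,\,c^p\ell(\cdot/c)$ multiplies both sides by $c^p$. Unless $X=0$ almost surely, we may therefore assume $\sigma_{a,\theta}(X)=1/2$.

\medskip\noindent\textbf{Step 1: Normalization.}
On $\{X\ne0\}$, let $\rho$ be the smallest number of the form $M2^{-k}$, $k\ge0$, with $\|X\|\le\rho$. Define
\[
U=\frac X\rho,\qquad \lambda=\frac{\rho^{\theta b/2}}{(\E\rho^{\theta b}\one\{X\ne0\})^{1/2}},\qquad \omega=\Big(\frac\lambda{\rho^p}\Big)^{1/(p-1)}.
\]
On $\{X=0\}$ put $U=0$, $\lambda=0$ and $\rho=\omega=1$; such samples contribute nothing and are omitted from all sums. Let $s=(p-1)a$. On $\{X\neq0\}$ we have $|\ip Uv/\omega|^{p-1}=|\ip Xv|^{p-1}\rho/\lambda$. Using $b(a-2)/2=a$ and $\rho\le2\|X\|$, we obtain
\begin{equation}\label{eq:norm}
\E\lambda^2=1,\qquad \sup_v\E\,\lambda^2\Big|\frac{\ip Uv}\omega\Big|^s\le\big(2\sigma_{a,\theta}(X)\big)^a=1.
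\end{equation}
Fix $s_1\in(2p-2,s)$. Then fix $\delta\in(0,1/2)$ so small that $s_2:=s_1/(1+2\delta)$ satisfies
\begin{equation}\label{eq:delta}
s_2(1/2-\delta)>p-1.
\end{equation}
A subscript $i$ refers to the sample $X_i$, and $z_i=\ip{U_i}v$.

\medskip\noindent\textbf{Step 2: Levels.}
Let $t$ range over $\{1,2,4,\dots\}$, and put
\[
\phi_{0,i}(z)=\ell(\rho_i[z]_{\omega_i}),\qquad \phi_{t,i}(z)=\ell(\rho_i[z]_{2t\omega_i})-\ell(\rho_i[z]_{t\omega_i}).
\]
These functions add up to $\ell(\rho_iz)$. The first is $\lambda_i$-Lipschitz. The function $\phi_{t,i}$ is $(2t)^{p-1}\lambda_i$-Lipschitz, vanishes on $[-t\omega_i,t\omega_i]$, and is bounded by $(2t)^{p-1}\lambda_i\,t\omega_i$. Moreover, $\sum_t|\phi_{t,i}(z)|\le|\rho_iz|^p\le\rho_i^pz^2$ for $|z|\le1$.

Let $T_i$ be the least $t$ with $\lambda_i^2t^{s_1-2}>N\omega_i^2$; it exists because $s_1>2$. The sets $I_t=\{i:t<T_i\}$ decrease in $t$, and
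\begin{equation}\label{eq:moderate}
\frac{\lambda_i}{t\omega_i}\le\sqrt N\,t^{-s_1/2}\qquad\text{for }i\in I_t.
\end{equation}
For every $v$,
\begin{equation}\label{eq:split}
\Big|\sum_i\eps_i\ell(\ip{X_i}v)\Big|\le\Big|\sum_i\eps_i\phi_{0,i}(z_i)\Big|+\sum_t\Big|\sum_{i\in I_t}\eps_i\phi_{t,i}(z_i)\Big|+\sum_i\rho_i^pz_i^2\,\one\{|z_i|>T_i\omega_i\}.
\end{equation}
By \eqref{eq:contraction}, the expected supremum of the first term is at most $2\,\E\|\sum_i\eps_i\lambda_iU_i\|\le2\sqrt N$.

\medskip\noindent\textbf{Step 3: Moderate coefficients.}
Define
\[
n_t=\sup_v\sum_{i\in I_t}\lambda_i^2\,\one\{|z_i|>t\omega_i/2\},\qquad \nu_t=\frac{\E n_t}N\le1.
\]
Apply Theorem~\ref{thm:sparse} conditionally on the data, with widths $t\omega_i$. Since $\sqrt{n\log(eV/n)}\lesssim n^{1/2-\delta}V^\delta$, H\"older's inequality and $\E\lambda^2=1$ give
\begin{equation}\label{eq:level}
\E\sup_v\Big|\sum_{i\in I_t}\eps_i\phi_{t,i}(z_i)\Big|\lesssim t^{p-1}\sqrt N\,\nu_t^{1/2-\delta}.
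\end{equation}

The same theorem controls $\nu_t$. For $t\ge4$, let $\chi_i(z)=\min\{1,(4|z|/(t\omega_i)-1)_+\}$, so that
\[
\one\{|z|>t\omega_i/2\}\le\chi_i(z)\le\one\{|z|>t\omega_i/4\}.
\]
Whether $i\in I_t$ depends only on $X_i$. Hence symmetrization, Markov's inequality and \eqref{eq:norm} give
\[
\E n_t\le N(4/t)^s+2\,\E\sup_v\Big|\sum_{i\in I_t}\eps_i\lambda_i^2\chi_i(z_i)\Big|.
\]
By \eqref{eq:moderate}, the functions $\lambda_i^2\chi_i/(4\sqrt N\,t^{-s_1/2})$, $i\in I_t$, satisfy the hypotheses of Theorem~\ref{thm:sparse} with constants $\lambda_i$ and widths $t\omega_i/4$. The corresponding value of $n$ is at most $n_{t/4}$, because $I_t\subset I_{t/4}$. Therefore
\[
\nu_t\le Ct^{-s}+Ct^{-s_1/2}\,\nu_{t/4}^{1/2-\delta},\qquad t\ge4.
\]
Note that $s_1/2+s_2(1/2-\delta)=s_2<s$. Choose $A\ge2^{s_2}$ with $C+C2^{s_2}A^{1/2}\le A$. Induction on $t$ gives $\nu_t\le At^{-s_2}$ for all $t$. By \eqref{eq:delta} and \eqref{eq:level}, the expected supremum of the second term in \eqref{eq:split} is $\lesssim\sqrt N$.

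\medskip\noindent\textbf{Step 4: Large coefficients.}
On the event $\mathcal E_k=\{X\ne0,\ \rho=M2^{-k}\}$, the variables $\lambda,\omega,T$ are constant. By \eqref{eq:norm}, Lemma~\ref{lem:peaks} applies to $Y=U\one_{\mathcal E_k}$ with $n=N/\lambda^2$. The definition of $T$ says precisely that $n\omega^2T^{2-s_1}<1$. So the expected supremum of the last term in \eqref{eq:split} is $\lesssim\sum_{k\ge0}(M2^{-k})^p\le2M^p$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sparse}}\label{sub:sparse}

If the set of indices with $\phi_i(\ip{u_i}v)\ne0$ were known in advance, \eqref{eq:contraction} would give $\sqrt n$. We show that this set can be described cheaply, scale by scale, with the perceptron algorithm \cite{Nov}, and that the supremum grows only by the cost of the description.

Write $\phi_i(v)$ for $\phi_i(\ip{u_i}v)$, and $\Lambda(S)=\sum_{i\in S}\lambda_i^2$. We may assume $n>0$. Replace the signs by Gaussians, and recall that $\phi_i(0)=0$. It then suffices to bound $\E\max_{v\in Q}\sum_ig_i\phi_i(v)$ for an arbitrary finite $Q\subset B_H$. Indices with $\omega_i>1$ contribute nothing. Divide the others into the groups
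\[
G_k=\{i:2^{-k-1}<\omega_i\le2^{-k}\},\qquad 0\le k\le k_*.
\]

\begin{lemma}\label{lem:tree}
Let $\mathcal A_{-1}=\{Q\},\mathcal A_0,\dots,\mathcal A_{k_*}$ be successively finer partitions of $Q$. For $0\le k\le k_*$, let $S_k(v)\subset G_k$ and $c_k(v)\ge0$ depend only on the cell of $\mathcal A_k$ that contains $v$. Assume that
\[
\sum_{A'\in\mathcal A_k,\ A'\subset A}e^{-c_k(A')}\le1\qquad\text{for every }A\in\mathcal A_{k-1},
\]
and that $S(v)=\bigcup_kS_k(v)$ satisfies $\Lambda(S(v))\le n'$ for all $v\in Q$. Then, for every $\mu>0$,
\[
\E\max_{v\in Q}\Big\{\sum_{i\in S(v)}g_i\phi_i(v)-\mu\sum_k4^{-k}c_k(v)\Big\}\le\sqrt{n'}+\frac{4n'}{3\mu}.
\]
\end{lemma}

\begin{proof}
Let $\psi_k(v)=(\phi_i(v)\one\{i\in S_k(v)\})_i\in\R^N$ and $\beta_k=4^k/\mu$. For $A\in\mathcal A_{k-1}$ and $\xi\in H$, define
\[
\Psi_k(A,\xi)=\E\max_{v\in A}\bigg\{\ip\xi v+\sum_{l\ge k}\Big(\ip g{\psi_l(v)}-\frac{c_l(v)}{\beta_l}-(\beta_k+\dots+\beta_l)|\psi_l(v)|^2\Big)\bigg\}.
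\]
We prove by downward induction on $k$ that
\begin{equation}\label{eq:induction}
\Psi_k(A,\xi)\le\Big(\|\xi\|^2+n'-\sum_{l<k}\Lambda(S_l(A))\Big)^{1/2}.
\end{equation}
For $k=k_*+1$ this holds because $Q\subset B_H$.

For a cell $A'\subset A$ of $\mathcal A_k$, let $Z_{A'}$ be the maximum over $v\in A'$ of the expression in braces, with the term $-c_k/\beta_k$ left out. By Jensen's inequality,
\[
\Psi_k(A,\xi)\le\frac1{\beta_k}\log\sum_{A'}e^{-c_k(A')}\,\E e^{\beta_kZ_{A'}}\le\max_{A'}\frac1{\beta_k}\log\E e^{\beta_kZ_{A'}}.
\]
The vectors $\psi_l(v)$ have disjoint supports. Apply \eqref{eq:maurey} with $\beta=\beta_k$ and $\psi=\sum_{l\ge k}\psi_l$. This turns the last expression into an expected maximum and removes $\beta_k$ from every quadratic penalty.

On $A'$ the set $S_k$ is fixed, and the variables $g_i$, $i\in S_k(A')$, occur only in $\ip g{\psi_k(v)}$. By \eqref{eq:contraction}, we may replace this term with $\ip{\xi'}v$, where $\xi'=\sum_{i\in S_k(A')}g_i\lambda_iu_i$. Hence
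\[
\Psi_k(A,\xi)\le\max_{A'}\E\,\Psi_{k+1}(A',\xi+\xi').
\]
Since $\E\|\xi+\xi'\|^2\le\|\xi\|^2+\Lambda(S_k(A'))$, the induction hypothesis and Jensen's inequality give \eqref{eq:induction}.

In particular, $\Psi_0(Q,0)\le\sqrt{n'}$. Finally, $|\psi_l(v)|^2\le4^{-l}\Lambda(S_l(v))$ and $\beta_0+\dots+\beta_l\le\frac43\,4^l/\mu$, so the quadratic penalties total at most $4n'/(3\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
For $j\ge0$, let
\[
\eta_j=2^{-j-4},\qquad \pi_j=16^{-j}\,\frac n{2V},
\]
and fix $J$ with $\pi_JV<\min_i\lambda_i^2$. For each $j\le J$ and each nonempty $G_k$, draw an infinite i.i.d.\ list of indices from $G_k$, with probabilities proportional to $\lambda_i^2$. The lists are independent of one another and of $g$.

\medskip\noindent\textbf{Step 1: The perceptron runs.}
Given $v\in Q$, run $j$ starts at $w=0$ and passes through phases $k=0,\dots,k_*$. In phase $k$, call $i\in G_k$ a \emph{violator} if $|\ip{u_i}{v-w}|>\eta_j2^{-k}$. As long as the violators have $\Lambda$-weight greater than $\pi_j\Lambda(G_k)$, continue reading list $(j,k)$ until a violator $i$ appears, and update
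\[
w\leftarrow w+\operatorname{sign}(\ip{u_i}{v-w})\,\eta_j2^{-k}u_i .
\]
Each update lowers $\|v-w\|^2$ by at least $\eta_j^24^{-k}$. So the numbers $m_{j,k}$ of updates satisfy
\begin{equation}\label{eq:budget}
\sum_k4^{-k}m_{j,k}\le\eta_j^{-2}.
\end{equation}
For $i\in G_k$, let $z_{j,i}$ be the value of $\ip{u_i}w$ at the end of phase $k$. Let $E_j$ be the union over $k$ of the violators left at the end of phase $k$. Then
\begin{equation}\label{eq:accuracy}
\Lambda(E_j)\le\pi_jV,\qquad |z_{j,i}-\ip{u_i}v|\le2\eta_j\omega_i\quad\text{for }i\notin E_j .
\end{equation}

\medskip\noindent\textbf{Step 2: Covering the nonzero terms.}
Let $S^j(v)$ consist of the indices $i$ for which $j$ is the first run with $|z_{j,i}|>(1-6\eta_j)\omega_i$. These sets are disjoint. Since $E_J$ is empty, \eqref{eq:accuracy} shows that $S^0(v),\dots,S^J(v)$ cover every $i$ with $\phi_i(v)\ne0$.

If $i\in S^0(v)\setminus E_0$, then $|\ip{u_i}v|>(1-8\eta_0)\omega_i=\omega_i/2$. If $i\in S^j(v)$ with $j\ge1$, then
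\[
|z_{j,i}-z_{j-1,i}|>6\eta_j\omega_i=(2\eta_j+2\eta_{j-1})\omega_i,
\]
so $i\in E_j\cup E_{j-1}$. Consequently,
\begin{equation}\label{eq:small}
\Lambda(S^j(v))\le9\cdot16^{-j}n\qquad\text{for all }j\le J,\ v\in Q.
\end{equation}

\medskip\noindent\textbf{Step 3: The cost of the description.}
The \emph{record} of phase $k$ in run $j$ consists of the signs of its $m=m_{j,k}$ updates and the numbers $W_1,\dots,W_m$ of list entries read for them. Give this record the cost
\[
c_{j,k}=-\log\bigg(\frac12\prod_{l=1}^m\frac14\,\pi_j(1-\pi_j)^{W_l-1}\bigg).
\]
The numbers $e^{-c_{j,k}}$ sum to one over all possible records. For fixed $v$, each $W_l$ is, given the past, geometric with success probability greater than $\pi_j$. So an update costs at most $\log(4e/\pi_j)$ in conditional expectation. By \eqref{eq:budget},
\begin{equation}\label{eq:cost}
\E\sum_k4^{-k}\sum_{j'\le j}c_{j',k}(v)\lesssim\sum_{j'\le j}\eta_{j'}^{-2}\log(4e/\pi_{j'})\lesssim4^j\log(1/\pi_j).
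\end{equation}

\medskip\noindent\textbf{Step 4: Conclusion.}
Fix $j$ and condition on the lists. Let $\mathcal A_k$ be the partition of $Q$ according to the records of phases $0,\dots,k$ in runs $0,\dots,j$. These records determine $S^j(v)\cap G_k$. Thus Lemma~\ref{lem:tree} applies with $S_k(v)=S^j(v)\cap G_k$, $c_k=\sum_{j'\le j}c_{j',k}$, and $n'$ given by \eqref{eq:small}.

Let $v^*$ maximize $\sum_ig_i\phi_i(v)$ over $Q$, with ties broken by a fixed rule. It depends only on $g$, so it is independent of the lists, and \eqref{eq:cost} holds at $v=v^*$. Optimizing over $\mu$, we find
\[
\E\sum_{i\in S^j(v^*)}g_i\phi_i(v^*)\lesssim\inf_{\mu>0}\Big\{\sqrt{n'}+\frac{n'}\mu+\mu\,4^j\log(1/\pi_j)\Big\}\lesssim2^{-j}\sqrt{n\big(j+\log(eV/n)\big)}.
\]
By Step 2, the sum of the left sides over $j\le J$ is $\E\max_{v\in Q}\sum_ig_i\phi_i(v)$. The sum of the right sides is $\lesssim\sqrt{n\log(eV/n)}$.
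\end{proof}

\section{Conclusions, discussion, and future directions}\label{sec:conclusions}

For every distribution, the expected deviation of a sample moment tensor is governed by a variance parameter and by the largest summand, up to an arbitrarily small change of one moment exponent. The Gaussian rate requires $2p$ moments in general, and more than $2p-2$ moments for vectors of bounded norm.

Some questions remain. Proposition~\ref{prop:examples}(a) rules out $a=2$ in Theorem~\ref{thm:general}, but in that example $\kappa_{2p}$ grows with $d$. We do not know whether $a=2$ is admissible with a constant depending on $\kappa_{2p}$; Theorem~\ref{thm:moments}(iii) determines the order of the deviation only under a density condition. We have not optimized the constants as $a\downarrow2$. It would also be of interest to extend Theorem~\ref{thm:process} to the uniformly convex index sets of \cite{GR} and to the asymmetric tensors of \cite{CS}.

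\appendix
\section{Proofs of the lemmas on large coefficients}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
Let $D_j$ be the supremum of $y_j^*(w)$ over all $w\in B_H$ that lie in the span of at most $j/h$ of the vectors $Y_i$. Clearly $D_j=0$ for $j<h$.

(a) Start with $E_0=\{0\}$, and let $P_k$ be the orthogonal projection onto $E_k$. Let $\alpha_k=\max_i|\ip{Y_i}{v-P_kv}|$, and obtain $E_{k+1}$ by adding a maximizing vector $Y_i$ to $E_k$. If $\alpha_k>0$, then
\[
\|v-P_{k+1}v\|^2\le\|v-P_kv\|^2-\alpha_k^2/\|Y_i\|^2 .
\]
Hence $\sum_k\alpha_k^2\le\max_i\|Y_i\|^2$. For $k=\lfloor j/h\rfloor$ we have $y_j^*(v)\le\alpha_k+y_j^*(P_kv)\le\alpha_k+D_j$. Take $\zeta_j=\alpha_{\lfloor j/h\rfloor}$.

(b) Let $k=\lfloor j/h\rfloor\le j/2$. Fix a nonempty set $S$ of at most $k$ indices. Condition on $(Y_i)_{i\in S}$, assumed nonzero, and let $E$ be their span. Suppose that $y_j^*(w)>\tau$ for some $w\in B_H\cap E$. Then at least $j/2$ indices $i\notin S$ satisfy $|\ip{Y_i}w|>\tau$.

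Let $\xi$ be uniform on $B_H\cap E$. By symmetry, each of these indices satisfies $|\ip{Y_i}{w+\xi}|>\tau$ with probability at least $1/2$. So at least a quarter of them do so with probability at least $1/3$. It follows that the set
\[
\big\{x\in2B_H\cap E:\ \#\{i\notin S:|\ip{Y_i}x|>\tau\}\ge j/8\big\}
\]
fills at least a fraction $2^{-k}/3$ of the volume of $2B_H\cap E$. By Chernoff's bound, a fixed $x$ belongs to this set with probability at most $(8eNF(\tau/2)/j)^{j/8}$. By Fubini's theorem and Markov's inequality, the conditional probability that such a $w$ exists is at most $3\cdot2^k(8eNF(\tau/2)/j)^{j/8}$.

We now sum over $S$. With $y=\min\{1,j/n\}$,
\[
\sum_{l\le k}\binom Nl\P(Y\ne0)^l\le\sum_{l\le k}\frac{n^l}{l!}\le y^{-k}e^{yn}\le e^j\max\{1,n/j\}^{j/h}.
\]
Multiplying the two estimates proves (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:peaks}]
Apply Lemma~\ref{lem:order} with $h\ge16$ so large that $1+8/h\le s/s_1$. By Markov's inequality, $NF(\tau)\le n(\omega/\tau)^s$. Let $x\ge1/2$ and $y=n/j$. For $\tau=x\omega$, the base of the power in Lemma~\ref{lem:order}(b) is at most
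\[
C2^s\max\{1,y\}^{8/h}\,y\,x^{-s}.
\]
Whenever $yx^{-s_1}\le1$, this is at most $C'yx^{-s_1}$, with $C'=C'(s,s_1)\ge1$. Indeed, if $y\ge1$, use $y^{1+8/h}x^{-s}\le(yx^{-s_1})^{s/s_1}$; if $y<1$, use $x\ge1/2$. Since $D_j=0$ unless $j/8\ge2$,
\[
\sum_j\P(D_j>x\omega)\le\sum_{j\ge1}\min\Big\{1,\frac{C'nx^{-s_1}}j\Big\}^2\le2C'nx^{-s_1}.
\]
Integrating in $x$ from $T/2$, and using $s_1>2$, we get
\[
\sum_j\E D_j^2\,\one\{D_j>T\omega/2\}\lesssim_{s,s_1}n\omega^2T^{2-s_1}.
\]
Finally, $y_j^*(v)\le2\max\{\zeta_j,D_j\}$. Hence, for every $v$,
\[
\sum_jy_j^*(v)^2\,\one\{y_j^*(v)>T\omega\}\le4h+4\sum_jD_j^2\,\one\{D_j>T\omega/2\},
\]
and the lemma follows by taking expectations.
\end{proof}

\end{document}
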